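\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Simultaneous uniformization by minimal surfaces and fibered hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Bers, every pair of marked Riemann surfaces lies at infinity of a unique quasi-Fuchsian manifold. We prove the corresponding theorem for minimal surfaces: any two distinct points of Teichm\"uller space bound a unique hyperbolic metric on $S\times[0,1]$ with minimal boundary. As an application, the volume of a hyperbolic mapping torus is the minimum of a displacement function on Teichm\"uller space, and the minimum points are exactly its embedded minimal fibers, stable or not.
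\end{abstract}
\maketitle

\section{Introduction}

Much of the theory of hyperbolic $3$-manifolds rests on describing them by Riemann surfaces. The model is Bers' simultaneous uniformization theorem \cite{Bers}, which uses the two surfaces at infinity of a quasi-Fuchsian manifold. A closed manifold fibering over the circle has no surface at infinity, and neither does its infinite cyclic cover. Both contain minimal surfaces, and in this article we show that these can take over the role.

The idea of parametrizing hyperbolic structures by minimal surfaces is due to Uhlenbeck \cite{Uhl} and was developed by Taubes \cite{Taubes}. It works very well when the principal curvatures are smaller than one, in which case the minimal surface is unique. Fibers lie outside this range, and Farre and Vargas Pallete \cite{FVP} and Huang and Lowe \cite{HL} showed that in many families they lie outside it by a definite amount. There, a single isotopy class can contain many minimal surfaces \cite{HW}. Our main result turns this failure of uniqueness into a global coordinate system.

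Let $S$ be a closed oriented surface of genus $g\ge2$ with Teichm\"uller space $\T$. A \emph{slab} is a smooth metric of curvature $-1$ on $S\times[0,1]$ whose boundary is minimal. We do not require the boundary to be stable, nor the metric to extend to a complete one. Let $\M$ be the space of slabs, with the $C^\infty$ topology, modulo diffeomorphisms isotopic to the identity. The conformal structures of $S\times\{0\}$ and $S\times\{1\}$, both oriented as $S$, define a map $\Pi:\M\to\T\times\T$.

\begin{theorem}\label{thm:main}
The map $\Pi$ is a homeomorphism onto the complement of the diagonal. In particular, for any two distinct points $X,Y\in\T$ there is a hyperbolic metric $N(X,Y)$ on $S\times[0,1]$, unique up to isotopy, whose boundary components are minimal surfaces of conformal types $X$ and $Y$.
\end{theorem}

It follows that a marked complete hyperbolic structure on $S\times\RR$, even a doubly degenerate one, is determined by the conformal types of any two disjoint minimal surfaces isotopic to $S\times\{0\}$, listed from bottom to top.

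Put $V(X,Y)=\Vol N(X,Y)$. This function is invariant under the mapping class group, and it contains both the volume and the minimal fibers of every hyperbolic mapping torus $M_\psi=S\times[0,1]/(x,0)\sim(\psi(x),1)$. By a \emph{minimal fiber} we mean an embedded minimal surface isotopic to the fiber.

\begin{theorem}\label{thm:volume}
For every pseudo-Anosov mapping class $\psi$,
\[
\Vol(M_\psi)=\min_{X\in\T}V(X,\psi X).
\]
Taking conformal structures gives a bijection between the minimal fibers of $M_\psi$ and the $\langle\psi\rangle$-orbits of points where the minimum is attained.
\end{theorem}

Thus even the unstable minimal fibers are absolute minimizers of a finite dimensional problem. The main new tool is a rigidity theorem that holds in any topology.

\begin{theorem}\label{thm:rigid}
Let $h_t$ be a smooth path of hyperbolic metrics on a compact oriented $3$-manifold $N$ such that $\partial N$ is minimal for $h_0$. If the pointwise conformal class and the mean curvature of $\partial N$ are stationary at $t=0$, then $\dot h_0$ is the Lie derivative of $h_0$ along a vector field that vanishes on $\partial N$.
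\end{theorem}

Prescribing the conformal class and the mean curvature of the boundary is Anderson's elliptic boundary value problem for Einstein metrics \cite{And08}, which he studied in dimension three for positive mean curvature in \cite{And11}. Theorem \ref{thm:main} solves it completely for hyperbolic metrics on $S\times[0,1]$ with mean curvature zero. The closest earlier uniformization theorems at finite distance are those of Schlenker \cite{Schl} and of Dular and Schlenker \cite{DS}. They prescribe the induced metric on a convex boundary, whereas our boundaries are saddle shaped at all but finitely many points. Brock \cite{Brock} proved that $\Vol(M_\psi)$ is comparable to the Weil--Petersson translation length of $\psi$, and explicit inequalities appear in \cite{KM,BB}. Rudd \cite{Rudd} approaches this comparison through scalar curvature and metrics with minimal fibers. Theorem \ref{thm:volume} is an exact formula of the same kind. Its proof combines Theorem \ref{thm:main} with Perelman's work in the manner of Agol, Storm and Thurston \cite{AST}.

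Here is a plan of the article. Section \ref{sec:rigid} proves Theorem \ref{thm:rigid}. In Section \ref{sec:compact} we bound the principal curvatures of a slab in terms of its conformal boundary, and deduce that $\Pi$ is proper away from the diagonal. In Section \ref{sec:unif} we show that $\Pi$ is a covering and count its sheets by looking at thin slabs. Section \ref{sec:tori} treats mapping tori, and Section \ref{sec:further} records some open questions.

\section{Infinitesimal rigidity with minimal boundary}\label{sec:rigid}

In this section $N$ is any compact connected oriented hyperbolic $3$-manifold with minimal boundary $\Sigma$, and $\dev:\widetilde N\to\HH^3$ is a developing map. Let $\nu$ be the outward normal and $I$ the induced metric, and put $Bx=\nabla_x\nu$, $A(x,y)=Bx\cdot y$, $H=\tr B$ and $Jx=\nu\times x$. Frames $(e_1,e_2,e_3)$ are positive and orthonormal, with $e_3=\nu$ along $\Sigma$. We prove the following form of Theorem \ref{thm:rigid}.

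\begin{prop}\label{prop:rigid}
Let $\rho_t:\pi_1N\to{\rm PSL}_2\CC$ be a smooth path of representations, and let $f_t:\partial\widetilde N\to\HH^3$ be a smooth family of $\rho_t$-equivariant immersions, where $\rho_0$ is the holonomy and $f_0$ is the restriction of $\dev$. Suppose that at $t=0$ we have $\dot H=0$ and $\dot I=2\varphi I$ for some function $\varphi$. Then the cocycle $\dot\rho_0$ is a coboundary.
\end{prop}

We use the formalism of Calabi and Weil, as adapted to manifolds with boundary by Hodgson and Kerckhoff \cite{HK}. Extend the dot and cross products complex bilinearly to $E=TN\otimes\CC$. The curvature tensor is $R(x,y)z=(x\times y)\times z$, so
\[
(d_Es)(x)=\nabla_xs+i\,x\times s
\]
is a flat connection, and it preserves the dot product. Its local parallel sections are $K-\frac i2\curl K$ with $K$ a Killing field. Hence $\dot\rho_0$ defines a class in $H^1(N;E)$.

For an $E$-valued $1$-form $\theta$ write $\theta_{ab}=\theta(e_a)\cdot e_b$. Then
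\begin{equation}\label{eq:skew}
(d_Es)_{12}-(d_Es)_{21}=(\curl s-2is)\cdot e_3,
\end{equation}
and likewise for cyclic permutations. Along $\Sigma$ we decompose a section as $s=\tau+m\nu$ with $\tau$ tangent. The key to the proof is to fix the gauge by the boundary condition in the next lemma, which is the Silver--M\"uller condition of electromagnetism.

\begin{lem}\label{lem:curl}
For every smooth section $F$ of $E$ there is a smooth section $s$ with $\curl s-2is=F$ in $N$ and $J\tau=-i\tau$ on $\Sigma$.
\end{lem}

\begin{proof}
On pairs $\xi=(s,p)$, with $p$ a complex function, consider the elliptic operator $D\xi=(\curl s+\nabla p,-\Div s)$. For the Hermitian $L^2$ product,
\begin{equation}\label{eq:green}
\langle D\xi,\xi'\rangle-\langle\xi,D\xi'\rangle=\int_\Sigma J\tau\cdot\bar\tau'+p\,\bar m'-m\,\bar p'.
\end{equation}
Give $D\mp2i$ the boundary conditions $p=0$ and $J\tau=\mp i\tau$. By \eqref{eq:green} the two problems are formal adjoints of each other.

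Both are elliptic. Indeed, consider a decaying solution of the model problem in $\{x_3<0\}$ with tangential frequency $(k,0)$, $k>0$. Then $p$ is harmonic and vanishes on the boundary, so $p=0$. It follows that $s$ is a multiple of $\nabla e^{k(ix_1+x_3)}$. Now $\tau$ is a multiple of $e_1$, which is not an eigenvector of $J$, so $s=0$.

Both problems are injective, because \eqref{eq:green} gives
\[
\operatorname{Im}\langle(D\mp2i)\xi,\xi\rangle=\mp\Big(\tfrac12\int_\Sigma|\tau|^2+2\int_N|\xi|^2\Big).
\]
So both are uniquely solvable, with smooth solutions for smooth data. Solve $(D-2i)\xi=(F,\frac1{2i}\Div F)$. Taking the divergence of the first component and substituting the second gives $\Delta p=4p$. Since $p$ vanishes on $\Sigma$, it vanishes identically.
\end{proof}

Form wedge products using the dot product, and define the Hermitian form
\[
b(\theta,\eta)=\frac1{2i}\int_\Sigma\theta\wedge\bar\eta.
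\]

\begin{lem}\label{lem:b}
Let $\theta$ be a $d_E$-closed $1$-form on $N$. If $(\theta_{ab})$ is symmetric, then $b(\theta,\theta)=\int_N|\theta|^2$. Symmetric or not, for every section $s$ we have
\begin{equation}\label{eq:b}
b(\theta,d_Es)=\int_\Sigma\theta_{13}\bar\tau_1+\theta_{23}\bar\tau_2-(\theta_{11}+\theta_{22})\bar m.
\end{equation}
\end{lem}

\begin{proof}
Closedness says that $d^\nabla\theta(x,y)=-i(x\times\theta(y)-y\times\theta(x))$. Hence for any $1$-form $\eta$,
\[
d^\nabla\theta\wedge\eta=-i\Big(\tr\theta\,\tr\eta-\sum_{a,b}\theta_{ab}\eta_{ba}\Big)\,d\!\Vol.
\]
If $\theta$ is symmetric then $\theta\wedge{\rm id}=0$. Differentiating and using $d^\nabla{\rm id}=0$, we get $\tr\theta=0$. Taking $\eta=\bar\theta$ now gives $d(\theta\wedge\bar\theta)=2i|\theta|^2d\!\Vol$, and Stokes' theorem proves the first claim.

For the second, $\overline{d_Es}=d_E\bar s-2i\,{\rm id}\times\bar s$, and $\theta\wedge d_E\bar s$ is exact. Therefore
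\[
b(\theta,d_Es)=-\int_\Sigma\big[\theta(e_1)\cdot(e_2\times\bar s)-\theta(e_2)\cdot(e_1\times\bar s)\big],
\]
which is \eqref{eq:b}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Let $v=\dot f_0$. Since $\dot I=2\varphi I$, there is a unique real vector field $w$ along $\partial\widetilde N$ such that $\nabla_xv=\varphi x+x\times w$ for all tangent $x$. A deck transformation changes $v$ by the Killing field given by $\dot\rho_0$, so it changes $\sigma=v+iw$ by the corresponding parallel section. Using a partition of unity, extend $\sigma$ over $\widetilde N$ with the same transformation rule. Then $\omega=d_E\sigma$ descends to a closed form on $N$ that represents $\dot\rho_0$. For $x$ tangent to $\Sigma$,
\[
\omega(x)=\varphi x+i\eta(x),\qquad\text{where }\eta(x)=\nabla_xw+x\times v\text{ is real}.
\]
The real part of $d_E\omega(e_1,e_2)=0$ reads $\varphi_1e_2-\varphi_2e_1=e_1\times\eta(e_2)-e_2\times\eta(e_1)$, where $\varphi_a=e_a\varphi$. Thus
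\begin{equation}\label{eq:omega}
\omega_{11}+\omega_{22}=2\varphi,\qquad\omega_{13}e_1+\omega_{23}e_2=-iJ\nabla\varphi.
\end{equation}
The normal varies by $\dot\nu=\nu\times w$, so
\begin{align*}
\dot A(x,y)&=\big(\nabla_x(\nu\times w)+R(v,x)\nu\big)\cdot y+Bx\cdot(\varphi y+y\times w)\\
&=(\nu\times\eta(x))\cdot y+\varphi A(x,y).
\end{align*}
Taking the trace gives $0=\dot H=\eta_{21}-\eta_{12}$. Consequently
\begin{equation}\label{eq:null}
\omega_{12}=\omega_{21}\ \text{ on }\Sigma,\qquad b(\omega,\omega)=\int_\Sigma\varphi(\eta_{12}-\eta_{21})=0.
\end{equation}

By \eqref{eq:skew} and Lemma \ref{lem:curl}, there is a section $s$ with $J\tau=-i\tau$ such that $\theta=\omega+d_Es$ is symmetric. Along $\Sigma$ we have $\curl s\cdot\nu=-\Div_\Sigma J\tau=i\Div_\Sigma\tau$. So \eqref{eq:skew} and \eqref{eq:null} give
\begin{equation}\label{eq:div}
\Div_\Sigma\tau=2m.
\end{equation}
Since $J\bar\tau=i\bar\tau$, equations \eqref{eq:b}, \eqref{eq:omega} and \eqref{eq:div} yield
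\[
b(\omega,d_Es)=\int_\Sigma(-\nabla\varphi\cdot\bar\tau-2\varphi\bar m)=\int_\Sigma\varphi\,(\Div_\Sigma\bar\tau-2\bar m)=0.
\]
Next, $(d_Es)_{11}+(d_Es)_{22}=\Div_\Sigma\tau$ because $H=0$, and $(d_Es)_{a3}$ is the $a$-th component of $\nabla m-B\tau-\tau$. Also $B\tau\cdot\bar\tau=\frac12H|\tau|^2=0$, because $\tau$ is an eigenvector of $J$. The second fundamental form therefore drops out of \eqref{eq:b}, and we obtain
\[
b(d_Es,d_Es)=-\int_\Sigma\big(|\tau|^2+2\operatorname{Re}(\bar m\Div_\Sigma\tau)\big)=-\int_\Sigma\big(|\tau|^2+4|m|^2\big).
\]
Adding up, $\int_N|\theta|^2=b(\theta,\theta)\le0$. Hence $\theta=0$ and $\omega$ is exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Apply the proposition to the developing maps of $h_t$. After composing these with a path of isometries, their derivative descends to a vector field $v$ on $N$, and $\dot h_0=\mathcal L_vh_0$. The boundary maps are harmonic to first order for the fixed conformal structure. So $v|_\Sigma$ lies in the kernel of the second variation of energy, $\int_\Sigma\sum_{a=1}^2(|\nabla_{e_a}v|^2+|e_a\times v|^2)$. This form is positive definite, so $v|_\Sigma=0$.
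\end{proof}

\section{Slabs with bounded conformal structures}\label{sec:compact}

We begin with two facts about an equivariant minimal immersion $\widetilde S\to\HH^3$. Let $X$ be its conformal structure, $h_X$ the hyperbolic metric, and $\pm\lambda$ the principal curvatures, with $\lambda\ge0$. As in \cite{Uhl}, the fundamental forms are $e^{2u}h_X$ and $\operatorname{Re}q$, where $q$ belongs to the space $Q(X)$ of holomorphic quadratic differentials. We have $\lambda=|q|e^{-2u}$, and the Gauss equation is
\begin{equation}\label{eq:gauss}
\Delta u+1=F(q,u):=e^{2u}+|q|^2e^{-2u},
\end{equation}
with the Laplacian and the norm taken in $h_X$.

\begin{lem}\label{lem:germ}
\begin{enumerate}
\item The holonomy of the immersion is nonelementary.
\item Along a sequence in which $X$ converges and $\lambda$ is uniformly bounded, the fundamental forms subconverge smoothly, up to isotopy.
\end{enumerate}
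\end{lem}

\begin{proof}
(1) Otherwise a subgroup of index at most two fixes a point $o\in\HH^3\cup\partial\HH^3$. Restrict to the surface either $\cosh d(o,\cdot)$ or a Busemann function of $o$. This function has invariant differential and positive Laplacian, which contradicts the divergence theorem on a finite cover of $S$.

(2) The maximum principle gives $u\le0$, so $F=(1+\lambda^2)e^{2u}$ and $q$ are bounded. By \eqref{eq:gauss} the oscillation of $u$ is bounded. Since $F$ has average one, $\max u$ is bounded below. Elliptic regularity finishes the proof.
\end{proof}

Call $N$ a \emph{normalized slab} if it is a slab rescaled to have curvature $-\epsilon^2$, with $0<\epsilon\le1$, and $\lambda\le1$ on the boundary. Using the normal exponential map, attach to $\widetilde N$ an exterior collar of width $1/2$, and call the result $\widehat N$. The developing map extends to a local isometry on $\widehat N$, and the projection of the collar to $\partial\widetilde N$ is $2$-Lipschitz. The \emph{thickness} $t(x)\in(0,\infty]$ at a boundary point $x$ is the first time at which the inward normal geodesic returns to the boundary.

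\begin{lem}\label{lem:thin}
Let $N_n$ be normalized slabs. Suppose that the distance in $\widehat N_n$ between $x_n,y_n\in\partial\widetilde N_n$ tends to zero, while their distance within $\partial\widetilde N_n$ is bounded away from zero or infinite. Then on every intrinsic ball of fixed radius about $x_n$, the thickness $t_n$ is eventually smooth and tends to zero smoothly. Moreover, $t_n/t_n(x_n)$ subconverges smoothly to a positive Jacobi field on the pointed limit of the boundary.
\end{lem}

\begin{proof}
Pull back $\partial\widetilde N_n$ by the exponential map of $\widehat N_n$ at $x_n$. In the ball of radius $1/2$ we see a properly embedded minimal surface with $\lambda\le1$. Its sheets are disjoint, so those passing close enough to the center are normal graphs over a disk of definite size in the central sheet. By hypothesis there is such a sheet besides the central one. All of them lie on the inner side, since the collar contains none, and the nearest is the graph of $t_n$.

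As both sheets are minimal, $t_n$ is a positive solution of a uniformly elliptic linear equation that converges to the Jacobi equation. The Harnack and Schauder estimates give the claims on a disk of definite size. Iterating gives them on any fixed ball.
\end{proof}

The next proposition is the main estimate. It uses the $3$-manifold and not just its boundary. The second step of the proof is a version, for an abstract manifold, of the half-space theorems of \cite{HM,BJO}.

\begin{prop}\label{prop:curv}
If $\Pi(N_n)$ converges in $\T\times\T$, then the principal curvatures of $\partial N_n$ are uniformly bounded.
\end{prop}

\begin{proof}
Suppose not. We pass to subsequences freely. Rescale $N_n$ so that $\max\lambda=1$, attained at a point $p_n$ of a boundary component $\Sigma_n$. We obtain normalized slabs with $\epsilon_n\to0$. Lift $p_n$ to $\widetilde\Sigma_n$, and identify the rescaled $\HH^3$ with $\RR^3$ by normal coordinates at $\dev_n(p_n)$.

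\smallskip
\emph{Step 1: the limit surface.} Since the conformal structures converge, the moduli of all annular covers of the $\Sigma_n$ have a common upper bound. The Gauss curvature of $\Sigma_n$ lies in $[-2,0]$, so the unit neighborhood of a closed geodesic of length $l$ in its annular cover has modulus at least ${\rm const}/l$. The injectivity radius of $\Sigma_n$ is therefore bounded below.

Thus $(\Sigma_n,p_n)$ converges smoothly to a complete surface $\Sigma_\infty$ with $\int|K|\le2\pi|\chi(S)|$, and the developing maps converge to a nonflat minimal immersion $f:\widetilde\Sigma_\infty\to\RR^3$. By Huber's theorem \cite{Huber}, $\Sigma_\infty$ is conformally a closed surface minus a finite set. An essential loop of $\Sigma_\infty$ is homotopic to a geodesic loop, so by nonpositive curvature it is essential in $\Sigma_n$ for large $n$. An essential loop around a puncture would violate the bound on moduli. Hence $\Sigma_\infty$ is either compact or conformally a plane.

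In the planar case we use the structure of complete minimal surfaces of finite total curvature \cite{JM}. The map $f$ is proper. For large $R$ it meets the sphere $S_R$ of radius $R$ transversely, along a single Jordan curve of $\Sigma_\infty$. After scaling by $1/R$, the image of this curve converges smoothly to a great circle traversed $m$ times, where $\int K=2\pi(1-m)$. As $f$ is not flat, $m\ge2$.

In this case choose open disks $D_n\subset\widetilde\Sigma_n$, identified with an exhaustion of $\Sigma_\infty$, that grow so slowly that $\dev_n-f\to0$ in $C^2(\overline D_n)$. By properness,
\begin{equation}\label{eq:proper}
\text{points of $\overline D_n$ with bounded images remain in a compact subset of $\Sigma_\infty$.}
\end{equation}
Put $P_n=\partial\widetilde N_n\setminus D_n$ in the planar case and $P_n=\partial\widetilde N_n\setminus\widetilde\Sigma_n$ in the compact case. Let $\delta_n$ be the distance to $P_n$ in $\widehat N_n$.

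\smallskip
\emph{Step 2: $\Sigma_\infty$ is a plane and $\delta_n(p_n)\to\infty$.} Suppose this fails. In the compact case, $\delta_n$ descends to $\Sigma_n$, and we let $\ell_n$ be its minimum there. In the planar case we may assume that $\delta_n$ converges locally uniformly on $\Sigma_\infty$, and we let $\ell_n$ be the infimum of the limit. In both cases we may assume that $\ell_n\to\ell\in[0,\infty]$, and that $\delta_n-\ell_n$ converges locally uniformly to a function $\beta$ on $\Sigma_\infty$ with $\inf\beta=0$.

Let $x_n\to x$ with $\beta(x)<1/4$, and take a shortest path from $x_n$ to $P_n$. We claim that for large $n$ it stays within $1/4$ of $\widetilde N_n$. A deeper excursion into the collar would end at a boundary point $x_n'$ with $\delta_n(x_n')\le\delta_n(x_n)-1/2$. In the compact case this contradicts the choice of $\ell_n$. In the planar case the path has bounded length, so by \eqref{eq:proper} the excursion starts in a compact subset of $\Sigma_\infty$. It then ends in one too, contradicting $\beta\ge0$.

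The path is therefore a geodesic segment at distance at least $1/4$ from $\partial\widehat N_n$. The unit intrinsic disk about its endpoint lies in $P_n$, by \eqref{eq:proper} in the planar case.

We now estimate the Laplacian of $\delta_n$ at $x_n$, dropping the index. Parametrize the segment by $r\in[0,\delta]$, starting from $P$. Let $\pm k$ be the principal curvatures of $P$ at that end, with $0\le k\le1$, and let $E_\pm$ be the parallel extensions of the principal directions. Vary the segment along the fields
\[
(\cosh\epsilon r+k\epsilon^{-1}\sinh\epsilon r)E_+,\qquad(\cosh\epsilon r)E_-,\qquad r\partial_r.
\]
The lengths of the varied paths, as a function of their endpoints, give a smooth function $h\ge\delta$ near $x$ with $h(x)=\delta(x)$ and $\nabla h=\partial_r$ at $x$. Put
\[
T=\tanh\epsilon\delta,\qquad\kappa=\frac{k(1-T^2)}{1+kT/\epsilon}\le\frac k{1+k\delta}\le\frac1{1+\delta}.
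\]
By the second variation formula, the Hessian of $h$ at $x$ is diagonal in the frame $(E_+,E_-,\partial_r)$, with entries $\epsilon T+\kappa$, then $\epsilon T-k(1-T^2)\le\epsilon T-\kappa$, and $0$. As $\Sigma$ is minimal, $\Delta_\Sigma h$ is the trace of this Hessian over $T_x\Sigma$. Hence
\[
\Delta_\Sigma h\le2\epsilon+\kappa\,(\nu\cdot E_-)^2\le2\epsilon+\frac{|\nabla^\Sigma h|^2}{1+h}.
\]
This says that $\Delta_\Sigma\log(1+\delta_n)\le2\epsilon_n/(1+\delta_n)$ in the barrier sense.

The functions $(1+\ell_n)\log\frac{1+\delta_n}{1+\ell_n}$ converge to $\Phi(\beta)$, where $\Phi(\beta)=(1+\ell)\log(1+\frac\beta{1+\ell})$ if $\ell<\infty$ and $\Phi(\beta)=\beta$ otherwise. So $\Phi(\beta)$ is superharmonic where $\beta<1/4$, and $\Phi(\min\{\beta,1/4\})$ is a bounded superharmonic function on all of $\Sigma_\infty$. By Step 1 it is constant. We conclude that $\beta\equiv0$, and we show next that this forces $f$ to be flat.

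If $\ell=0$, Lemma \ref{lem:thin} gives a positive Jacobi field on $\widetilde\Sigma_\infty$. Then $f$ is stable, and a complete two-sided stable minimal surface in $\RR^3$ is a plane \cite{FCS}.

If $\ell>0$, fix any $x$ and consider the segments above. Any geodesic segment within $1/4$ of the developed image of one of them lifts to $\widehat N_n$, so it can be used to bound $\delta_n$ from above. If $\ell=\infty$, let $z$ be the point at distance $R$ along the limiting ray from $f(x)$. Since $\beta\equiv0$, we get $|f(x')-z|\ge R$ for $x'$ near $x$. So $\lambda(x)\le1/R$ for every $R$.

If $0<\ell<\infty$, the disks of $P_n$ about the endpoints converge to a minimal disk in $\RR^3$. In the same way, the distance between points of that disk and points of $f$ has a local minimum $\ell$ at the limiting segment. Write the two surfaces as graphs over the tangent plane at $f(x)$, with traceless Hessians $A'$ and $A$. Then for all $\xi,\xi'$,
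\[
\ell^{-1}|\xi-\xi'|^2+A'(\xi',\xi')-A(\xi,\xi)\ge0.
\]
Setting $\xi=\xi'$ gives $A=A'$. This nonnegative quadratic form then vanishes on the diagonal, so the diagonal is in its kernel, and $A=0$.

In each case $f$ is flat. This contradiction completes Step 2.

\smallskip
\emph{Step 3: the end of $f$.} Fix a small $\eta>0$ and then a large $R$. Let $\gamma_n$ be the Jordan curve $D_n\cap\dev_n^{-1}(S_R)$, and let $G_n$ be the component of $\dev_n^{-1}(S_R)\subset\widetilde N_n$ that contains it. By Step 2, for large $n$ the only points of $\partial\widetilde N_n$ in the intrinsic $10R$-neighborhood of $\gamma_n$ in $G_n$ are those of $\gamma_n$. This neighborhood is locally isometric to a round sphere of radius close to $R$, in which no geodesic of length $4R$ minimizes. So it is all of $G_n$.

Thus $G_n$ is a compact connected surface with boundary $\gamma_n$, immersed in a sphere, which we scale to have radius one. The total geodesic curvature of $\gamma_n$ is small, so Gauss--Bonnet shows that $G_n$ has area at most $2\pi+\eta$. On the other hand, the image of $\gamma_n$ winds $m$ times around a thin equatorial band. The numbers of preimages of points in the two complementary caps therefore differ by $m$, and $G_n$ has area at least $m(2\pi-\eta)$. This is impossible for $m\ge2$.
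\end{proof}

We say that a sequence of slabs \emph{collapses} if, up to isotopy, the following hold: the fundamental forms of $S\times\{0\}$ converge smoothly; $N_n$ is the region between this surface and the normal graph of a function $t_n\to0$; and $t_n/\int t_n$ converges smoothly to a positive Jacobi field.

\begin{prop}\label{prop:compact}
Suppose that $\Pi(N_n)\to(X,Y)$. Then a subsequence either converges in $\M$ or collapses. In the second case $X=Y$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:curv} and Lemma \ref{lem:germ}, we may assume that the fundamental forms of both boundary components converge smoothly, and that the holonomies $\rho_n$ converge to a nonelementary $\rho$. One fixed rescaling normalizes all the $N_n$.

Suppose first that the minimum of the thickness tends to zero. By Lemma \ref{lem:thin}, $t_n\to0$ smoothly on a whole boundary component. The normal exponential map $\{0\le r\le t_n\}\to N_n$ is a local diffeomorphism of compact manifolds that takes boundary to boundary. It is therefore a covering, and it is an isomorphism on $\pi_1$, so it is a diffeomorphism. Each boundary component is now a small graph over the other. So a subsequence collapses, and $X=Y$.

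Otherwise we may assume that the thickness is bounded below, so that $\partial N_n$ has an embedded collar of definite width. We claim that the diameter of $N_n$ is bounded. By \cite{ABB}, a Riemannian manifold with boundary is locally ${\rm CAT}(-1)$ if the sectional curvatures of its interior and of its boundary are at most $-1$. The boundary here has curvature $-1-\lambda^2$, so $\widetilde N_n$ is ${\rm CAT}(-1)$.

The image of $\rho$ contains a Schottky group, so there are $a,b\in\pi_1S$ with $\rho([a,b])$ loxodromic. Fix $x\in\widetilde S$, and let $c_n$ be the geodesic of $\widetilde N_n$ from $(x,0)$ to $(x,1)$. Both $a$ and $b$ move its endpoints by a bounded amount. Suppose its length tends to infinity. By ${\rm CAT}(-1)$ comparison, on any subsegment of fixed length about the midpoint, $a$ and $b$ then act as translations along $c_n$ by bounded amounts, up to an error tending to zero. So $[a,b]$ moves the midpoint by an amount tending to zero. As $\dev_n$ is $1$-Lipschitz, this contradicts the choice of $a$ and $b$.

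By equivariance, the distance from $(x,0)$ to $(x,1)$ is bounded uniformly in $x$ and $n$. The geodesics between these points define a map $S\times[0,1]\to N_n$ that is the identity on the boundary. It has degree one, so it is onto, and the claim follows.

Now attach the exterior collars to $N_n$. Balls of a fixed small radius centered on $\partial N_n$ have definite volume. By the diameter bound and the Bishop--Gromov inequality along a chain of balls, the same holds at every point of $N_n$. So the injectivity radius is bounded below \cite{CGT}. By Cheeger--Gromov compactness, along a subsequence there are diffeomorphisms $\phi_n:N_\infty\to N_n$ under which the metrics converge smoothly to a hyperbolic metric with minimal boundary.

The restrictions of the $\phi_n$ to the boundary are uniformly bilipschitz for a fixed metric on $S\times\{0,1\}$, so we may assume they are all homotopic. Then the $\phi_n$ are all isotopic \cite{Wald}, and $N_n$ converges in $\M$.
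\end{proof}

\section{Thin slabs and uniformization}\label{sec:unif}

We use two standard facts about an equivariant harmonic immersion of $\widetilde S$ in $\HH^3$. By negative curvature, it is the only equivariant harmonic map for its conformal structure $X$ and its representation $\rho$. Also, the second variation of energy is positive definite, so by the implicit function theorem the harmonic map persists and varies smoothly as $(X,\rho)$ varies.

\begin{prop}\label{prop:cover}
The image of $\Pi$ misses the diagonal, and $\Pi$ maps each component of $\M$ homeomorphically onto the complement of the diagonal.
\end{prop}

\begin{proof}
Suppose that $\Pi(N)=(X,X)$. After an isotopy, $\dev(\cdot,0)$ and $\dev(\cdot,1)$ are harmonic for the same conformal structure, so they are equal. The geodesic homotopy from $\dev$ to $(x,r)\mapsto\dev(x,0)$ is equivariant and stationary on the boundary. By Stokes' theorem $\Vol N=0$, which is absurd.

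Next we show that $\Pi$ is a local homeomorphism. Let $N$ be a slab with $\Pi(N)=(X_0,Y_0)$ and holonomy $\rho_0$. Since $\rho_0$ is nonelementary, the nearby conjugacy classes of representations form a manifold of real dimension $12g-12$ with tangent space $H^1(N;E)$ \cite{Gold}. For $(X,Y,\rho)$ near $(X_0,Y_0,\rho_0)$, let
\[
\Psi(X,Y,\rho)\in Q(X)\oplus Q(Y)
\]
be the pair of Hopf differentials of the two harmonic maps. It vanishes exactly when both maps are conformal minimal immersions.

Suppose that $\Psi(X_0,Y_0,\rho_t)$ has zero derivative at $t=0$. Then the harmonic maps are conformal to first order, and hence minimal to first order. By Proposition \ref{prop:rigid}, $\dot\rho_0$ is a coboundary. So $\partial_\rho\Psi$ is injective, and it is an isomorphism by counting dimensions. Thus $\Psi=0$ has a locally unique solution $\rho(X,Y)$, which depends smoothly on $(X,Y)$.

By the Ehresmann--Thurston principle \cite[I.1.7]{CEG}, hyperbolic structures on a slight enlargement of $N$ are locally parametrized by their holonomy. In the structure with holonomy $\rho(X,Y)$, the two minimal immersions give embedded surfaces close to $\partial N$. They bound a slab that depends continuously on $(X,Y)$. By the local uniqueness of $\rho(X,Y)$ and the uniqueness of harmonic maps, every slab near $N$ arises in this way. So $\Pi$ is a local homeomorphism.

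The space $\M$ is Hausdorff, since isometries between convergent sequences of metrics subconverge. By Proposition \ref{prop:compact}, $\Pi$ is proper as a map to the complement of the diagonal. Its restriction to each component is therefore a covering. The target is homeomorphic to $\RR^{6g-6}\times(\RR^{6g-6}\setminus\{0\})$, which is connected and simply connected.
\end{proof}

It remains to show that $\M$ has exactly one component. Fix $X\in\T$. For a solution $(q,u)$ of \eqref{eq:gauss}, the Jacobi operator multiplied by $e^{2u}$ is $L=-\Delta+F_u(q,u)$. Let $Z$ be the set of solutions for which the lowest eigenvalue of $L$ is zero. For these, $\ker L$ is spanned by a positive function $w$, which we normalize by $\int w=1$. Also $q\ne0$, since otherwise $L>0$. The following lemma is essentially contained in \cite[Theorem 4.4]{Uhl}.

\begin{lem}\label{lem:ray}
Exactly one point of $Z$ lies over each open ray from the origin in $Q(X)$.
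\end{lem}

\begin{proof}
Fix $q\ne0$. Let $t_*$ be the supremum of the $t\ge0$ for which there is a solution $(tq,u)$ with $L>0$. The implicit function theorem at $(0,0)$ gives $t_*>0$. Since $F\ge2t|q|$ and $F$ has average one, $t_*$ is finite. Complete two-sided stable minimal surfaces in $\HH^3$ have uniformly bounded curvature \cite{Schoen}. So by Lemma \ref{lem:germ} there is a solution $(t_*q,u)$ with $L\ge0$. It lies in $Z$, for otherwise it could be continued past $t_*$.

Now suppose that $(q,u)$ and $(tq,v)$ are in $Z$, with $t\ge1$, and let $w$ belong to the first. Subtracting the two equations and integrating against $w$, we get
\[
\int w\,\big[F(tq,v)-F(q,u)-F_u(q,u)(v-u)\big]=0.
\]
Since $F$ is strictly convex in $u$ and strictly increasing in $|q|$, this forces $v=u$ and $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A pair $(q,u)$ determines the metric $I=e^{2u}h_X$, a traceless operator $B$ with $I(B\cdot,\cdot)=\operatorname{Re}q$, and the metric
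\begin{equation}\label{eq:fermi}
dr^2+I\big((\cosh r+\sinh r\,B)\,\cdot\,,(\cosh r+\sinh r\,B)\,\cdot\,\big)
\end{equation}
near $S\times\{0\}$ in $S\times\RR$. This metric is hyperbolic when \eqref{eq:gauss} holds. For a function $w$ and a small number $a$, let $\mathcal P(q,u,w,a)$ be $a^{-1}e^{2u}$ times the mean curvature of the graph of $aw$. With $u,w\in C^{2,\alpha}$ and values in $C^\alpha$, this extends smoothly to $a=0$, where it equals $Lw$.

Let $W$ be the set of solutions $(q,u,w,a)$ of
\[
F(q,u)-\Delta u-1=0,\qquad\mathcal P(q,u,w,a)=0,\qquad\textstyle\int w=1,\qquad w>0.
\]
Then $W\cap\{a=0\}$ is identified with $Z$. A point of $W$ with $a>0$ gives the slab $\{0\le r\le aw\}$, which by elliptic regularity varies continuously in $\M$.

At a point of $Z$, the derivative of the first two equations with $a$ fixed is
\[
(\dot q,\dot u,\dot w)\longmapsto\big(L\dot u+F_q\dot q,\ L\dot w+(F_{uu}\dot u+F_{uq}\dot q)\,w\big),\qquad\textstyle\int\dot w=0.
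\]
This is a Fredholm operator of index $6g-7$, and we claim that it is onto. The image of $L$, even on functions of mean zero, is $w^\perp$. The direction $\dot q=q$ supplies what is missing in the first component, because $\int w|q|^2e^{-2u}>0$. The direction $\dot u=w$ does not change the first component and supplies what is missing in the second, because $\int F_{uu}w^3>0$.

It follows that $Z$ is a manifold of dimension $6g-7$, and that near each point of $Z$ the set $W$ is the product of a ball in $Z$ with an interval in $a$. By Lemma \ref{lem:ray} and invariance of domain, $Z$ is homeomorphic to the unit sphere of $Q(X)$. In particular it is nonempty and connected.

The part $a>0$ of a product neighborhood is nonempty and connected, so its slabs lie in a single component of $\M$. This assigns a component of $\M$ to each point of $Z$ in a locally constant way. Hence all points of $Z$ give the same component $\M_0$.

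Let $\M_1$ be any component. By Proposition \ref{prop:cover} it contains slabs $N_n$ with $\Pi(N_n)=(X,Y_n)$ and $Y_n\to X$. No subsequence converges in $\M$, because $\Pi$ misses the diagonal. By Proposition \ref{prop:compact}, a subsequence collapses. Its terms then come from points $(q_n,u_n,t_n/\!\int t_n,\int t_n)$ of $W$ that converge to a point of $Z$. So $\M_1=\M_0$, and Proposition \ref{prop:cover} completes the proof.
\end{proof}

\section{Mapping tori and their minimal fibers}\label{sec:tori}

Let $\psi$ be pseudo-Anosov, so that $M_\psi$ is hyperbolic by Thurston's theorem. We let $\psi$ act on $\T$ by pushing forward. For a metric $h$ on a compact $3$-manifold $N$ with scalar curvature $R$, put
\[
\mathcal E_h(w)=\int_N\big(8|\nabla w|^2+Rw^2\big)+2\int_{\partial N}Hw^2,\qquad\mathcal Y_h(w)=\frac{\mathcal E_h(w)}{\|w\|_{L^6}^2}.
\]
The Yamabe quotient is conformally invariant, in the sense that $\mathcal Y_{v^4h}(w)=\mathcal Y_h(vw)$. We use the following consequence of Perelman's work, for which see \cite[\S93]{KL} and \cite{AST}: if $M$ is a closed hyperbolic $3$-manifold, then every smooth metric $h$ on $M$ satisfies
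\begin{equation}\label{eq:perelman}
\inf\mathcal Y_h\le-6\Vol(M)^{2/3}.
\end{equation}

\begin{lem}\label{lem:glue}
Let $h$ be any smooth metric on $N=S\times[0,1]$, with boundary metrics $I_0$ and $I_1$. Suppose that $\phi^*I_1=c^4I_0$ for a diffeomorphism $\phi$ in the class $\psi$ and a positive function $c$. Then the infimum of $\mathcal Y_h$ over the nonzero $w\in H^1(N)$ satisfying
\begin{equation}\label{eq:match}
w(x,0)=c(x)\,w(\phi(x),1)
\end{equation}
is at most $-6\Vol(M_\psi)^{2/3}$.
\end{lem}

\begin{proof}
By conformal invariance we may assume that $c=1$. Gluing by $\phi$ in normal coordinates gives a Lipschitz metric $h$ on $M_\psi$, and \eqref{eq:match} says that $w\in H^1(M_\psi)$. The distributional scalar curvature is $R$ plus $2(H_0+H_1)$ times the area measure of the seam, where $H_0$ and $H_1$ are the outward mean curvatures. So $\mathcal E_h$ is the Yamabe energy of the glued metric.

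After an integration by parts in charts, the curvature term of this energy is a sum of terms of the forms $\partial h\,\partial h\,w^2$, $\partial h\,w\,\partial w$ and $\partial h\,w^2$, with coefficients continuous in $h$. Mollifying gives smooth metrics $h_j$ that are uniformly Lipschitz and converge to $h$ in $W^{1,p}$ for all $p<\infty$. Since $H^1\subset L^6$, the quadratic forms $\mathcal E_{h_j}$ converge to $\mathcal E_h$ in norm on $H^1$. The uniform Lipschitz bound shows that functions with $\|w\|_{L^6}=1$ and $\mathcal E_{h_j}(w)\le0$ are bounded in $H^1$. So \eqref{eq:perelman} passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Fix $X\in\T$. Since $\psi X\ne X$, Theorem \ref{thm:main} provides the slab $N(X,\psi X)$. Denote its metric by $h$ and its volume by $V$. There is a conformal map $\phi$ in the class $\psi$ from the bottom to the top. Since $R=-6$ and $H=0$, H\"older's inequality gives
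\begin{equation}\label{eq:holder}
\mathcal E_h(w)\ge8\int_N|\nabla w|^2-6V^{2/3}\|w\|_{L^6}^2.
\end{equation}
By Lemma \ref{lem:glue} we conclude that $V(X,\psi X)\ge\Vol(M_\psi)$.

The lifts of a minimal fiber to the infinite cyclic cover are marked by $S$, and their conformal structures form a $\langle\psi\rangle$-orbit in $\T$. By the uniqueness in Theorem \ref{thm:main}, the region between two consecutive lifts is $N(X,\psi X)$ for some $X$ in this orbit. Its volume is $\Vol(M_\psi)$, so the orbit consists of minimum points. A least area surface homotopic to the fiber exists and is a minimal fiber \cite{SY,FHS}, so the formula for the volume follows. By the uniqueness of harmonic maps, distinct minimal fibers give distinct orbits.

Conversely, suppose that $V=\Vol(M_\psi)$. By Lemma \ref{lem:glue} and \eqref{eq:holder}, there are functions $w_j$ satisfying \eqref{eq:match} with $\|w_j\|_{L^6}=1$ and $\nabla w_j\to0$ in $L^2$. They subconverge in $H^1$ to a nonzero constant, which still satisfies \eqref{eq:match}. Hence $c=1$, and $\phi$ is an isometry.

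To compare the second fundamental forms, let $k$ be any symmetric $2$-tensor on $N$ whose restrictions to the two boundary components correspond under $\phi$. Put $h_t=h+tk$, and let $V_t$ be its volume. Let $\mu_t$ be the lowest eigenvalue of $\mathcal E_{h_t}$ on all of $H^1(N)$, relative to the $L^2$ norm. The eigenvalue $\mu_0=-6$ is simple, with constant eigenfunction. For small $t$ we have $\mu_t<0$, so H\"older's inequality and Lemma \ref{lem:glue} give
\[
\mu_tV_t^{2/3}\le\inf\mathcal Y_{h_t}\le-6\Vol(M_\psi)^{2/3}=\mu_0V_0^{2/3}.
\]
Thus $\mu_tV_t^{2/3}$ has zero derivative at $t=0$. To first order, $\mu_t$ is the Rayleigh quotient of the constant function. Since $h$ is Einstein with minimal boundary, the first variation of the Einstein--Hilbert action gives
\[
0=\frac d{dt}\Big|_{t=0}V_t^{-1/3}\Big(\int_NR_t+2\int_{\partial N}H_t\Big)=-V^{-1/3}\int_{\partial N}\langle A,k\rangle.
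\]
As $k$ is arbitrary on the bottom, the outward second fundamental forms satisfy $\phi^*A_1=-A_0$.

By \eqref{eq:fermi}, gluing by $\phi$ now gives a smooth hyperbolic metric on $M_\psi$. By Mostow rigidity it is isometric to the original one by a map homotopic to the identity. The image of the seam is an embedded minimal surface that is homotopic, and hence isotopic \cite{Wald}, to the fiber. Its orbit in $\T$ is that of $X$.
\end{proof}

\section{Further discussion}\label{sec:further}

We close with three questions that are not settled here.

It is conjectured that no hyperbolic mapping torus is foliated by minimal fibers; see \cite{And83,Hass}. This possibility also has to be excluded by hypothesis in the last section of \cite{FVP}. By Theorem \ref{thm:volume}, such a foliation would give a curve of minimum points of $X\mapsto V(X,\psi X)$. The conjecture would therefore follow from showing that the minimum points are isolated.

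The function $V$ is symmetric and positive, and by Proposition \ref{prop:compact} it extends continuously by zero to the diagonal. The equality $V(X,Y)+V(Y,X')=V(X,X')$ holds whenever the interior of $N(X,X')$ contains an embedded minimal surface of type $Y$ parallel to the boundary. We do not know whether the triangle inequality always holds. If it does, then $V$ is an invariant metric on $\T$ in which the translation length of every pseudo-Anosov map equals the volume of its mapping torus.

Finally, Theorem \ref{thm:rigid} holds for every compact oriented $N$, while our count of sheets uses the diagonal. Suppose that $N$ carries a convex cocompact hyperbolic structure, has incompressible boundary, and is not an interval bundle. We expect that its hyperbolic metrics with minimal boundary are parametrized by the whole Teichm\"uller space of $\partial N$.

\end{document}
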